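\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\renewcommand{\phi}{\varphi}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}^\sigma}
\newcommand{\Cen}{\operatorname{Cen}}

\begin{document}

\title[Rigidity of simple locally compact groups]{Automatic continuity and rigidity of simple locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a second countable, topologically simple, locally compact group with a closed subgroup that is not unimodular. We show that $G$ has only one Polish and only one $\sigma$-compact locally compact group topology, unless $G$ is a complex Lie group. If $G$ is totally disconnected, then every abstract homomorphism with dense image from any locally compact group to $G$ is continuous, whatever its kernel. The proofs use no linear or geometric structure on $G$. They extend to groups without uniscalar normal subgroups, to non-amenable hyperbolic groups, and to Zariski-dense representations over non-archimedean local fields.
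\end{abstract}

\maketitle

\section*{Introduction}

When does the multiplication of a locally compact group determine its topology? For semisimple Lie groups this question goes back to Cartan \cite{Car}, van der Waerden \cite{vdW} and Freudenthal \cite{Freu}. Braun, Hofmann and Kramer \cite{BHK} gave it the following form.

Let $\cK$ be the class $\cP$ of Polish spaces, the class $\cL$ of $\sigma$-compact locally compact spaces, or any other \emph{almost Polish} class (see \ref{Background}). A subset of a member of $\cK$ is \emph{$\cK$-analytic} if it is a continuous image of a member of $\cK$. For $\cP$ these are the analytic sets, and for $\cL$ the $\sigma$-compact sets.

\smallskip\noindent\textbf{Rigidity.}
{\em A topological group $G\in\cK$ is rigid within $\cK$ if every abstract surjective homomorphism from a group in $\cK$ onto $G$ with $\cK$-analytic kernel is continuous and open.}

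\smallskip
We call a second countable locally compact group \emph{rigid} if it is rigid within both $\cP$ and $\cL$. Such a group has no second group topology in either class, and all its automorphisms are continuous.

By \cite{BHK}, which extends \cite{Kra}, a centerless connected simple Lie group is rigid unless it is complex. The proof depends on the structure theory of real Lie groups. All other topologically simple locally compact groups are totally disconnected, and for them no comparable theory exists. Even the compactly generated ones fall into uncountably many local isomorphism classes \cite{Cas}. Our first result is that the same answer holds under a very weak hypothesis.

\smallskip\noindent\textbf{Theorem A.}
{\em Let $G$ be a second countable, topologically simple, locally compact group with a closed subgroup that is not unimodular. Then $G$ is rigid if and only if $G$ is not a complex Lie group.}

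\smallskip
See Theorem~\ref{SimpleThm}. The hypothesis holds for isotropic simple algebraic groups over local fields, for the simple complete Kac--Moody groups over finite fields, for the simple groups of Burger--Mozes and for the Neretin groups. We know of no non-compact, non-discrete, compactly generated simple group in the literature for which it fails; compare \cite{Cap,CRW}. Earlier results in the totally disconnected case use additional structure. Borel and Tits \cite{BT} compare algebraic groups with each other, McCallum \cite{McC} treats Weyl transitive groups on buildings, and the uniqueness results in \cite{CRW,LW} rest on locally normal or commensurated subgroups.

Simplicity is not essential. We call a subgroup $H$ of a locally compact group $G$ \emph{uniscalar in $G$} if the image of each $h\in H$ in $G/G^\circ$ normalizes some compact open subgroup of $G/G^\circ$.

\smallskip\noindent\textbf{Theorem B.}
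{\em A second countable locally compact group $G$ is rigid if it satisfies the following two conditions.
\begin{enumerate}[\rm(1)]
\item The identity component $G^\circ$ is a centerless Lie group, possibly trivial, whose Lie algebra is a sum of absolutely simple ideals.
\item No nontrivial closed normal subgroup of $G$ that centralizes $G^\circ$ is uniscalar in $G$.
\end{enumerate}
If $G$ is moreover totally disconnected and compactly generated, then it is rigid within every almost Polish class containing it.}

\smallskip
This is Theorem~\ref{GeneralThm}. For compact targets, some condition on the kernel is indispensable \cite[1.3]{BHK}. For the totally disconnected groups in Theorem~B and locally compact domains, we need neither this condition, nor surjectivity, nor any countability assumption on the domain. See Theorem~\ref{DenseThm}.

\smallskip\noindent\textbf{Theorem C.}
{\em Let $G$ be a second countable, totally disconnected, locally compact group in which no nontrivial closed normal subgroup is uniscalar. Then every abstract homomorphism with dense image from a locally compact group to $G$ is continuous.}

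\smallskip
In particular, every locally compact group topology on $G$ refines the given one. The closest earlier results concern actions on trees \cite{Bass,Alp,Ros} and discrete targets \cite{Dud,KV}.

A locally compact group is \emph{hyperbolic} if it has a compact generating set whose word metric is Gromov hyperbolic. For these groups no assumption on uniscalar subgroups is needed, see Theorem~\ref{HyperbolicThm}.

\smallskip\noindent\textbf{Theorem D.}
{\em Among the non-amenable hyperbolic locally compact groups without nontrivial compact normal subgroups, $\operatorname{PSL}_2(\CC)$ is the only one that is not rigid.}

\smallskip
For algebraic targets, density can be replaced by the hypotheses familiar from superrigidity. This is Theorem~\ref{LinearThm}.

\smallskip\noindent\textbf{Theorem E.}
{\em Let $\mathbf G$ be an absolutely simple adjoint group over a non-archimedean local field $k$. An abstract homomorphism from a locally compact group to $\mathbf G(k)$ is continuous if its image is Zariski-dense and not relatively compact.}

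\smallskip
Section~\ref{PolishSection} extends Theorem~C to Polish domains in two situations. Section~\ref{OpenSection} lists the cases that we cannot decide.

\section*{The strategy}

The discontinuity of an abstract homomorphism $\phi:K\to G$ is measured by a closed subgroup $S(\phi)\subseteq G$, which is normal if $\phi$ has dense image. The method of \cite{BHK} is to construct a whole basis of identity neighborhoods in $G$ whose preimages have the Baire property. We show that a \emph{single} such neighborhood already contains $S(\phi)$ in its closure. If $G$ is simple, this neighborhood need not be small or compact. It only has to fail to be dense.

A suitable neighborhood is given by divisibility. In any locally compact group, each element near the identity is a commuting product of an infinitely $2$-divisible and an infinitely $3$-divisible element. This property is expressed by equations, and it is preserved by abstract homomorphisms. On the other hand, Willis' scale function is continuous, takes integer values, and satisfies $s(g^n)=s(g)^n$. Hence the open set of elements of scale larger than $1$ contains no such product, and $S(\phi)$ is uniscalar. Theorems D and E follow when the scale is replaced by other discrete measures of translation. The idea of playing divisibility against an integral translation length comes from the work of Bass \cite{Bass} and Alperin \cite{Alp} on trees.

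\section{Examples and counterexamples}

\subsection{Groups to which the theorems apply}\label{Unimodular}
Let $G$ be totally disconnected and locally compact, and let $H$ be a closed subgroup. If $h\in H$ normalizes a compact open subgroup $V\subseteq G$, then $h$ normalizes $V\cap H$, so the modular function of $H$ is $1$ at $h$. Thus a subgroup of $G$ containing a closed non-unimodular subgroup is never uniscalar in $G$.

Proper parabolic subgroups of simple algebraic groups over local fields are not unimodular. Neither are end stabilizers in non-compact closed boundary-transitive automorphism groups of thick locally finite trees. The Neretin groups contain such groups as closed subgroups. For Kac--Moody groups and other groups acting on buildings, see \cite{BRW}. The adelic group $\operatorname{PGL}_n(\mathbb A_\QQ)$ satisfies the conditions of Theorem~B, since each nontrivial normal subgroup of its non-archimedean part contains some $\operatorname{PSL}_n(\QQ_p)$.

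\subsection{Theorem C fails whenever there is a compact normal subgroup}\label{Ultra}
This is a variant of \cite[1.3]{BHK}. Let $M\neq\{1\}$ be compact and normal in $G$, and let $\lambda:M^\NN\to M$ be the limit along a free ultrafilter. Then
\[
M^\NN\rtimes G\longrightarrow G,\qquad (m,g)\longmapsto\lambda(m)g,
\]
is a surjective homomorphism. It is discontinuous, because $\lambda$ is nontrivial and vanishes on the dense subgroup of finitely supported sequences.

\subsection{It is not enough to exclude compact normal subgroups}
Let $G=\QQ_p\rtimes\ZZ$, where the generator acts as multiplication by $p$. This group is hyperbolic, amenable and not unimodular, and it has no nontrivial compact normal subgroup. Every $\QQ$-linear bijection of $\QQ_p$ extends to an automorphism of $G$, so $G$ is not rigid. Here the normal subgroup $\QQ_p$ is uniscalar.

\subsection{The image must be large}
An ultralimit as in \ref{Ultra} gives a discontinuous homomorphism $\operatorname{PGL}_2(\ZZ_p)^\NN\to\operatorname{PGL}_2(\QQ_p)$ whose image is compact, open and Zariski-dense. So density is needed in Theorem~C, and unboundedness in Theorem~E.

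\section{Baire category and the separating group}

\subsection{Background}\label{Background}
All spaces are Hausdorff, and $[x,y]=xyx^{-1}y^{-1}$. A set is \emph{almost open} if it differs from an open set by a meager set. The almost open sets form a $\sigma$-algebra. Following \cite{BHK}, a class $\cK$ of spaces is \emph{almost Polish} if it is closed under finite products and closed subspaces, its members are Lindel\"of, its nonempty members are not meager in themselves, and all $\cK$-analytic sets are almost open. A topological group in $\cK$ is a Baire space, since countably many translates of any nonempty open set cover it.

We use three results from \cite{BHK}, valid for every almost Polish class $\cK$.
\begin{enumerate}[(R1)]
\item Finite products of $\cK$-analytic sets are $\cK$-analytic. So are their images and preimages under continuous maps between members of $\cK$ \cite[Section~2]{BHK}.
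\item A continuous surjective homomorphism between groups in $\cK$ is open \cite[Theorem~2.9]{BHK}.
\item A Lie group $Q\in\cK$ is rigid within $\cK$ if $Q^\circ$ has finite center and its Lie algebra is a sum of absolutely simple ideals \cite[Theorem~A]{BHK}.
\end{enumerate}

\subsection{The separating group}
Let $\phi:K\to G$ be an abstract homomorphism between topological groups. Put
\[
S(\phi)=\bigcap_W\overline{\phi(W)},
\]
where $W$ runs through the identity neighborhoods of $K$. This is the analogue of the separating space of a linear map. It is called the characteristic group in \cite{RS}.

Let $\Gamma\subseteq K\times G$ be the closure of the graph of $\phi$. Then $\Gamma$ is a group and $\{1\}\times S(\phi)=\Gamma\cap(\{1\}\times G)$. Hence $S(\phi)$ is a closed subgroup normalized by $\overline{\phi(K)}$, and $\Gamma$ consists of the pairs $(k,\phi(k)s)$ with $k\in K$ and $s\in S(\phi)$.

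The next two lemmas are standard.

\begin{Lem}\label{Nonmeager}
Suppose that $K$ is a Baire space and that $G$ is Lindel\"of. Let $W\subseteq K$ and $O\subseteq G$ be open, and suppose that $D=W\cap\phi^{-1}(O)$ is nonempty. Then $D$ is not meager, and $D$ lies in the interior of $\overline D$.
\end{Lem}
\begin{proof}
After a translation we may assume that a given point of $D$ is $1$. Choose open identity neighborhoods with $W_1^{-1}W_1\subseteq W$ and $O_1^{-1}O_1\subseteq O$. Countably many left translates of $O_1$ cover $G$. So $D_1=W_1\cap\phi^{-1}(gO_1)$ is nonmeager for some $g\in G$. Since $D_1^{-1}D_1\subseteq D$, the set $D$ is not meager. Since $\overline{D_1}$ has nonempty interior, $\overline D\supseteq\overline{D_1}^{\,-1}\overline{D_1}$ is a neighborhood of $1$.
\end{proof}

\begin{Lem}\label{ClosedGraph}
Suppose that $K$ is a Baire space and that $G$ is locally compact and second countable. If $S(\phi)=\{1\}$, then $\phi$ is continuous.
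\end{Lem}
\begin{proof}
The graph of $\phi$ is closed. If $C\subseteq G$ is a compact identity neighborhood, then $\phi^{-1}(C)$ is the projection of a closed subset of $K\times C$, and hence closed. By Lemma~\ref{Nonmeager} it is an identity neighborhood.
\end{proof}

The following zero-one law replaces the construction of a neighborhood basis.

\begin{Prop}\label{ZeroOne}
Suppose that $K$ is a Baire space and that $G$ is Lindel\"of, and let $A\subseteq G$. Each of the following conditions implies that $S(\phi)\subseteq\overline A$.
\begin{enumerate}[\rm(1)]
\item The set $\phi^{-1}(A)$ is comeager in an open identity neighborhood $W\subseteq K$.
\item The set $A$ is an identity neighborhood and $\phi^{-1}(A)$ is almost open.
\end{enumerate}
\end{Prop}
\begin{proof}
Assume (1), and let $O$ be an open set meeting $S(\phi)$. Then $W\cap\phi^{-1}(O)$ is nonempty, so it is not meager by Lemma~\ref{Nonmeager}. Therefore it meets $\phi^{-1}(A)$, and $O$ meets $A$.

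We show that (2) implies (1). Let $D$ be the preimage of the interior of $A$, and let $W$ be the interior of $\overline D$. By Lemma~\ref{Nonmeager} we have $1\in W$. Suppose that the almost open set $W\setminus\phi^{-1}(A)$ is not meager. Then it is comeager in a nonempty open set $W'\subseteq W$, and so $W'\cap D$ is meager. But $W'\cap D$ is nonempty because $W'\subseteq\overline D$. This contradicts Lemma~\ref{Nonmeager}.
\end{proof}

\subsection{Diophantine sets}\label{Diophantine}
We call $A\subseteq G$ \emph{diophantine} if there are words $w_1,\dots,w_r$ in variables $x,y_1,\dots,y_m$ and constants from $G$ such that
\[
A=\{x\in G\mid w_1(x,y)=\dots=w_r(x,y)=1\text{ for some }y\in G^m\}.
\]
Translates of diophantine sets are diophantine.

Suppose that $K\in\cK$ and that $\phi$ is surjective, with $\cK$-analytic kernel $N$. Lift the constants to $K$. The words then define a continuous map $w:K\times K^m\to K^r$, and $\phi^{-1}(A)$ is the projection of $w^{-1}(N^r)$ to $K$. So $\phi^{-1}(A)$ is $\cK$-analytic by (R1). If $\cK=\cP$, this remains true for countably many words in countably many variables, because countable products of Polish spaces are Polish and countable products of analytic sets are analytic.

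\begin{Thm}\label{Criterion}
Let $G$ be a second countable locally compact group. Suppose that $G$ has a diophantine identity neighborhood whose closure contains no nontrivial closed normal subgroup. Then $G$ is rigid within every almost Polish class containing it.

In particular, this holds if $G$ is topologically simple and has a diophantine subset with nonempty interior which is not dense.
\end{Thm}
\begin{proof}
Let $K\in\cK$ and let $\phi:K\to G$ be surjective with $\cK$-analytic kernel. By \ref{Diophantine} and Proposition~\ref{ZeroOne}, the closed normal subgroup $S(\phi)$ is trivial. Now apply Lemma~\ref{ClosedGraph} and (R2).
\end{proof}

For example, the squares in $\operatorname{SL}_3(\RR)$ form an identity neighborhood that misses the open set of matrices with a simple negative eigenvalue. This proves again that $\operatorname{SL}_3(\RR)$ is rigid.

\section{Divisibility and translations}

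\subsection{Gauges, translations and soft elements}
A \emph{gauge} on an abstract group $H$ is a function $\ell:H\to[0,\infty)$ such that
\begin{enumerate}[\rm(1)]
\item $\ell(h^n)=|n|\,\ell(h)$ for all $h\in H$ and $n\in\ZZ$,
\item $\ell(gh)\le\ell(g)+\ell(h)$ whenever $g$ and $h$ commute, and
\item the nonzero values of $\ell$ are bounded away from $0$.
\end{enumerate}
We call $g\in G$ a \emph{translation} if some gauge on the centralizer $\Cen_G(g)$ is nonzero at $g$. For a topological group $G$, we write $T(G)$ for the interior of the set of translations. If $\ell$ is a continuous gauge on $G$, then $T(G)$ contains every $g$ with $\ell(g)>0$.

We call $x\in G$ \emph{soft} if there are $y_n,z_n\in\Cen_G(x)$, for $n\ge0$, with
\[
x=y_0z_0,\qquad y_0=y_n^{2^n},\qquad z_0=z_n^{3^n}\qquad\text{for all }n.
\]
Abstract homomorphisms map soft elements to soft elements.

\begin{Lem}\label{NotTranslation}
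If $x$ is soft, or if $x$ is a $q$th power for infinitely many $q\in\NN$, then $x$ is not a translation.
\end{Lem}
\begin{proof}
Let $\ell$ be a gauge on $\Cen_G(x)$. By (1) and (3), it vanishes on each element that has roots of arbitrarily large order in $\Cen_G(x)$. All roots of $x$ commute with $x$, which settles the second case. In the first case we get $\ell(y_0)=\ell(z_0)=0$. Since $y_0$ commutes with $z_0=y_0^{-1}x$, condition (2) gives $\ell(x)=0$.
\end{proof}

\begin{Lem}\label{SoftNeighborhood}
The soft elements of a locally compact group $G$ form an identity neighborhood.
\end{Lem}
\begin{proof}
By Iwasawa's splitting theorem, there are a connected Lie group $L$, a compact group $C$ and an open continuous homomorphism $L\times C\to G$; see \cite{Iwa} and \cite[Theorem~4.1]{HM}. So it suffices to show that each element $(\exp X,c)\in L\times C$ is soft.

Let $B$ be the compact abelian group $\overline{\langle c\rangle}$. The sets
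\[
Y_n=\{(a^{2^n},b^{3^n})\mid a,b\in B,\ a^{2^n}b^{3^n}=c\}
\]
are compact and decreasing. They are nonempty because $2^n$ and $3^n$ are coprime. Let $(y,z)$ lie in their intersection. Then $(\exp X,c)=(\exp X,y)(1,z)$, and both factors have the required roots in the abelian group $\exp(\RR X)\times B$.
\end{proof}

Every compactly generated, totally disconnected, locally compact group acts vertex-transitively, with compact open stabilizers, on a connected graph of finite degree \cite{KM}. Such a graph is called a \emph{Cayley--Abels graph}. It is quasi-isometric to the group. The following consequence is well known.

\begin{Lem}\label{Primes}
Let $G$ be compactly generated, totally disconnected and locally compact, without nontrivial compact normal subgroups. Then there are an open subgroup $U$ and a number $d$ such that each element of $U$ is a $q$th power for every prime $q>d$.
\end{Lem}
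\begin{proof}
Let $d$ be the degree of a Cayley--Abels graph. The kernel of the action is compact, so the action is faithful. Let $U_n$ be the pointwise stabilizer of the ball of radius $n$ about a fixed vertex, and put $U=U_0$. Each $U_n/U_{n+1}$ embeds in a finite power of $\operatorname{Sym}(d)$. Thus $U$ is an inverse limit of finite groups of order prime to $q$. By compactness, its $q$th power map is surjective.
\end{proof}

The next theorem is the main step.

\begin{Thm}\label{MainThm}
Let $G$ be a second countable locally compact group and let $\phi:K\to G$ be an abstract homomorphism. Then $S(\phi)\cap T(G)=\varnothing$ in each of the following cases.
\begin{enumerate}[\rm(1)]
\item The group $K$ is locally compact.
\item The group $K$ is Polish, and $\phi$ is surjective with analytic kernel.
\item The group $K$ belongs to an almost Polish class $\cK$, the map $\phi$ is surjective with $\cK$-analytic kernel, and $G$ is as in Lemma~\ref{Primes}.
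\end{enumerate}
\end{Thm}
\begin{proof}
Since $T(G)$ is open, it suffices to find a set $A\subseteq G$ without translations such that $S(\phi)\subseteq\overline A$. For the sets chosen below, the absence of translations is Lemma~\ref{NotTranslation}.

In cases (1) and (2), let $A$ be the set of soft elements of $G$. In case (1), Lemma~\ref{SoftNeighborhood} gives an identity neighborhood $W\subseteq K$ of soft elements. Then $S(\phi)\subseteq\overline{\phi(W)}\subseteq\overline A$.

In case (2), we apply Lemma~\ref{SoftNeighborhood} to $G$ instead, and see that $A$ is an identity neighborhood. Softness is the solvability of a countable system of equations, so $\phi^{-1}(A)$ is analytic by \ref{Diophantine}. Proposition~\ref{ZeroOne} gives $S(\phi)\subseteq\overline A$.

In case (3), let $A$ consist of the elements that are $q$th powers for all primes $q>d$. This is an identity neighborhood by Lemma~\ref{Primes}. It is a countable intersection of diophantine sets, so $\phi^{-1}(A)$ is almost open. Again Proposition~\ref{ZeroOne} applies.
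\end{proof}

\section{Groups without uniscalar normal subgroups}

\subsection{The scale}
Let $G$ be totally disconnected and locally compact. For a compact open subgroup $V$, put $\delta_V(g)=[gVg^{-1}:gVg^{-1}\cap V]$. The \emph{scale} of $g$ is the positive integer $s(g)=\min_V\delta_V(g)$. Willis \cite{W1,W2} proved that $s$ is continuous, that $s(g^n)=s(g)^n$ for $n\ge0$, and that $s(g)=s(g^{-1})=1$ if and only if $g$ normalizes a compact open subgroup. M\"oller \cite{Mo} proved that
\[
s(g)=\lim_{n\to\infty}\delta_V(g^n)^{1/n}\qquad\text{for every }V.\leqno{(*)}
\]

\begin{Lem}\label{ScaleLemma}
Let $G$ be a locally compact group. A subgroup of $G$ that is disjoint from $T(G)$ is uniscalar in $G$.
\end{Lem}
\begin{proof}
We compute scales in $G/G^\circ$. Compact open subgroups satisfy
\[
[V_1:V_1\cap V_3]\le[V_1:V_1\cap V_2]\,[V_2:V_2\cap V_3],
\]
whence $\delta_V(gh)\le\delta_V(g)\delta_V(h)$. By $(*)$ we get $s(gh)\le s(g)s(h)$ for commuting $g,h$. Therefore
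\[
\ell(g)=\log s(gG^\circ)+\log s(g^{-1}G^\circ)
\]
is a continuous gauge on $G$; its nonzero values are at least $\log2$. So $\ell$ vanishes outside $T(G)$.
\end{proof}

The following result contains Theorem~C.

\begin{Thm}\label{DenseThm}
Let $\phi:K\to G$ be an abstract homomorphism between locally compact groups, with $G$ second countable. Either $\phi$ is continuous, or $\overline{\phi(K)}$ normalizes a nontrivial closed subgroup which is uniscalar in $G$.
\end{Thm}
\begin{proof}
The closed group $S(\phi)$ is normalized by $\overline{\phi(K)}$. It is uniscalar in $G$ by Theorem~\ref{MainThm}(1) and Lemma~\ref{ScaleLemma}. If it is trivial, then $\phi$ is continuous by Lemma~\ref{ClosedGraph}.
\end{proof}

Next we prove Theorem~B.

\begin{Thm}\label{GeneralThm}
Let $G$ be a second countable locally compact group satisfying conditions {\rm(1)} and {\rm(2)} of Theorem~B. Then $G$ is rigid. If $G$ is totally disconnected and compactly generated, then it is rigid within every almost Polish class containing it.
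\end{Thm}
\begin{proof}
Let $\cK$ be $\cL$ or $\cP$, let $K\in\cK$, and let $\phi:K\to G$ be surjective with $\cK$-analytic kernel. By Theorem~\ref{MainThm}(1),(2) and Lemma~\ref{ScaleLemma}, the closed normal subgroup $S(\phi)$ is uniscalar in $G$.

We claim that $S(\phi)$ lies in $D=\Cen_G(G^\circ)$. We may assume that $G^\circ\ne\{1\}$. The continuous homomorphism $\operatorname{Ad}:G\to\operatorname{Aut}(\operatorname{Lie}(G^\circ))$ has kernel $D$. As $G^\circ$ is semisimple and centerless, it is mapped isomorphically onto the identity component of the target. Hence $Q=\operatorname{Ad}(G)$ is an open subgroup of the target, and (R3) applies to $Q$. The connected Lie group $G^\circ$ has a finitely generated dense subgroup \cite[Lemma~4.3]{BHK}. So $D$ is the centralizer of a finite set, and in particular diophantine. Thus the kernel $\phi^{-1}(D)$ of $\operatorname{Ad}\circ\phi:K\to Q$ is $\cK$-analytic, and $\operatorname{Ad}\circ\phi$ is continuous by (R3). It follows that $\operatorname{Ad}(S(\phi))\subseteq S(\operatorname{Ad}\circ\phi)=\{1\}$, as claimed.

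Condition (2) now gives $S(\phi)=\{1\}$. So $\phi$ is continuous by Lemma~\ref{ClosedGraph} and open by (R2).

Finally, let $G$ be totally disconnected and compactly generated. Compact subgroups are uniscalar, because the scale is bounded on them and $s(g^n)=s(g)^n$. So $G$ is as in Lemma~\ref{Primes}. The same proof then works for every almost Polish class, by Theorem~\ref{MainThm}(3).
\end{proof}

\section{Rigidity of simple groups}

A topologically simple locally compact group is connected or totally disconnected. In view of \ref{Unimodular}, the following result therefore implies Theorem~A. It also covers many uniscalar groups.

\begin{Thm}\label{SimpleThm}
Let $G$ be a second countable, topologically simple, locally compact group.
\begin{enumerate}[\rm(1)]
\item If $G$ is connected, then $G$ is rigid if and only if it is not a complex Lie group.
\item If $G$ is totally disconnected and not uniscalar, then $G$ is rigid.
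\item If $G$ is totally disconnected and has two nontrivial subgroups with open normalizers which centralize each other, then $G$ is rigid.
\end{enumerate}
\end{Thm}
\begin{proof}
Part (1) is contained in \cite{BHK}. Indeed, by the Gleason--Yamabe theorem $G$ is a centerless Lie group with simple Lie algebra. If this algebra is absolutely simple, then (R3) applies. Otherwise $G$ is complex, and discontinuous automorphisms of $\CC$ induce discontinuous automorphisms of $G$.

Part (2) is a special case of Theorem~\ref{GeneralThm}.

For (3), pick $a\ne1$ in the first subgroup and $b\neq1$ in the second. Then
\[
A=\{x\in G\mid[xax^{-1},b]=1\}
\]
is a closed diophantine identity neighborhood. If $A\neq G$, we apply Theorem~\ref{Criterion}. If $A=G$, then $b$ centralizes the closed normal subgroup generated by $a$, which is $G$. So the center is nontrivial, and $G$ is abelian. Its compact open subgroups are then normal and form a neighborhood basis, so $G$ is discrete. In this case we apply Theorem~\ref{Criterion} to the set $\{1\}$.
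\end{proof}

\section{Rigidity of hyperbolic groups}

\subsection{Hyperbolic groups and their isometries}\label{HypFacts}
Let $G$ be a non-amenable hyperbolic locally compact group without nontrivial compact normal subgroups. By \cite[Section~5]{CCMT}, either $G$ is an open subgroup of the isometry group of a non-compact rank one symmetric space, or $G$ is totally disconnected. In the second case, a Cayley--Abels graph of $G$ is hyperbolic, and $G$ fixes no point of its boundary.

An isometry $g$ of a geodesic $\delta$-hyperbolic space with base point $o$ is \emph{loxodromic} if $(g^no)_{n\in\ZZ}$ is a quasi-geodesic. This holds if and only if
\[
d(o,g^{2n}o)>d(o,g^no)+2\delta\quad\text{for some }n\ge1,\leqno{(**)}
\]
see \cite[Chapter~9]{CDP}. A group of isometries without loxodromic elements either has bounded orbits or has exactly one limit point in the boundary \cite[Section~3]{CCMT}.

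\begin{Lem}\label{Loxodromic}
Let a topological group $G$ act with open vertex stabilizers on a connected, locally finite, hyperbolic graph. Then every loxodromic element of $G$ lies in $T(G)$.
\end{Lem}
\begin{proof}
Fix a vertex $o$. By $(**)$ the loxodromic elements form an open set. So it suffices to show that a loxodromic element $g$ is a translation.

Put $C=\Cen_G(g)$. For $c\in C$, the quasi-geodesics $(g^no)$ and $(cg^no)=(g^nco)$ have the same constants and the same endpoints. By the Morse lemma, the distance from $co$ to $\langle g\rangle o$ is bounded independently of $c$. Balls are finite, so $Co$ is a finite union of $\langle g\rangle$-orbits. Hence $C_o\times\langle g\rangle$ has finite index $m$ in $C$, where $C_o$ is the stabilizer of $o$.

Let $\chi:C\to\ZZ$ be the transfer of the projection $C_o\times\langle g\rangle\to\langle g\rangle\cong\ZZ$. As $g$ is central, $\chi(g)=m$. Thus $|\chi|$ is a gauge on $C$ which is nonzero at $g$.
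\end{proof}

The following result implies Theorem~D.

\begin{Thm}\label{HyperbolicThm}
Let $G$ be as in \ref{HypFacts}, and not isomorphic to $\operatorname{PSL}_2(\CC)$. Then $G$ is rigid within every almost Polish class containing it. If $G$ is totally disconnected, then every abstract homomorphism with dense image from a locally compact group to $G$ is continuous.
\end{Thm}
\begin{proof}
Suppose first that $G$ is totally disconnected. It acts faithfully on a Cayley--Abels graph, so it is second countable. Let $\phi$ have dense image and be as in case (1) or (3) of Theorem~\ref{MainThm}. By Lemma~\ref{Loxodromic}, the normal subgroup $S(\phi)$ contains no loxodromic element. A unique limit point of $S(\phi)$ would be fixed by $G$. So $S(\phi)$ has bounded orbits. Being closed, it is compact, and hence trivial. Both claims follow from Lemma~\ref{ClosedGraph} and (R2).

In the Lie case, (R3) applies unless the symmetric space is real hyperbolic $3$-space. It remains to consider the full isometry group $G$ of that space. Every nontrivial normal subgroup of $G$ contains $G^\circ\cong\operatorname{PSL}_2(\CC)$, since $G^\circ$ is simple and has trivial centralizer.

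Let $\sigma$ be the reflection in a point; it reverses the orientation. An isometry has a fixed point if and only if it commutes with a conjugate of $\sigma$. So the set $A$ of such isometries is diophantine. The derivative of $\sigma$ at its fixed point is $-1$, so $A$ is a neighborhood of $\sigma$ by the implicit function theorem. By $(**)$, the closure of $A$ contains no loxodromic element. If $g$ is a loxodromic glide reflection, then $\sigma g\in G^\circ\setminus\overline{\sigma A}$. Hence Theorem~\ref{Criterion} applies to $\sigma A$.
\end{proof}

\section{The proof of Theorem E}

\begin{Thm}\label{LinearThm}
Let $\mathbf G$ be an absolutely simple adjoint group over a non-archimedean local field $k$, and let $K$ be a locally compact group. If $\phi:K\to\mathbf G(k)$ is a discontinuous homomorphism with Zariski-dense image, then $\phi(K)$ is relatively compact.
\end{Thm}
\begin{proof}
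After a finite extension of $k$, there is a nontrivial absolutely irreducible $k$-representation $\rho:\mathbf G\to\operatorname{SL}_n$. Let $r(g)\ge1$ be the largest absolute value of an eigenvalue of $\rho(g)$. The function $r$ is continuous, and submultiplicative on commuting pairs. Moreover $r(g)^{n!}$ lies in the discrete group $|k^*|$. So $\log r(g)+\log r(g^{-1})$ is a continuous gauge on $\mathbf G(k)$. By Theorem~\ref{MainThm}(1), it vanishes on $S=S(\phi)$. Consequently $|\operatorname{tr}\rho(s)|\le1$ for all $s\in S$.

By Lemma~\ref{ClosedGraph} we have $S\ne\{1\}$. The Zariski closure of $S$ is normalized by $\phi(K)$, so it is normal, and hence equal to $\mathbf G$. By Burnside's theorem, $\rho(S)$ contains a basis $b_1,\dots,b_{n^2}$ of $\operatorname M_n(k)$. The trace form is nondegenerate and $|\operatorname{tr}(\rho(s)b_i)|\le1$ for all $s\in S$ and all $i$. Thus $\rho(S)$ is bounded.

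For $g\in\phi(K)$, each $\rho(g)b_i\rho(g)^{-1}$ lies in $\rho(S)$. So $\phi(K)$ has bounded image under the conjugation representation $\mathbf G\to\operatorname{SL}(\operatorname M_n)$. This homomorphism has finite kernel. It is therefore a finite morphism, and proper on $k$-points. Hence $\phi(K)$ is relatively compact.
\end{proof}

\section{Polish groups and arbitrary kernels}\label{PolishSection}

We can drop the condition on the kernel for Polish domains if we restrict either the domain or the target. Both proofs use limit arguments of the kind introduced by Dudley \cite{Dud}.

An element of a topological group is \emph{recurrent} if each identity neighborhood contains one of its positive powers. Rosendal \cite{Ros} used the density of such elements to study actions on trees.

\begin{Thm}\label{RecurrentThm}
Let $G$ be as in Theorem~C. Let $K$ be a Polish group whose recurrent elements are dense in an open identity neighborhood $W$. Then every abstract homomorphism $\phi:K\to G$ with dense image is continuous.
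\end{Thm}
\begin{proof}
We claim that $\phi(k)$ is not a translation if $k$ is recurrent. Write the abelian Polish group $B=\overline{\langle k\rangle}$ additively, and choose a complete invariant metric $d$ on it. A gauge on $\Cen_G(\phi(k))$ pulls back to a gauge $\ell$ on $B$, and we must show that $\ell(k)=0$.

Put $m_0=1$. For $j\ge1$, recurrence allows us to choose a positive integer $e_j$ divisible by $m_0,\dots,m_{j-1}$, with $d(0,(e_j/m_i)k)<2^{-j}$ for all $i<j$. We then put $c_j=e_1+\dots+e_j$ and $m_j=jc_j$. The series $x_i=\sum_{j>i}(e_j/m_i)k$ converge, and $x_0=c_ik+m_ix_i$ for $i\geq1$. Hence
\[
\ell(x_i)\le\frac{\ell(x_0)+c_i\ell(k)}{ic_i}\longrightarrow0.
\]
So $\ell(x_i)=0$ for all large $i$. From $e_{i+1}k=m_ix_i-m_{i+1}x_{i+1}$ we obtain $\ell(k)=0$.

The recurrent elements form a $G_\delta$-set, which is comeager in $W$. We apply Proposition~\ref{ZeroOne}(1) to the set of non-translations of $G$, and get $S(\phi)\cap T(G)=\varnothing$. Lemmas \ref{ScaleLemma} and \ref{ClosedGraph} finish the proof.
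\end{proof}

The next result is close to Slutsky's theorem on free products \cite{Slu}.

\begin{Prop}\label{TreeProp}
Let a Polish group $K$ act abstractly on a tree. If some $a\in K$ fixes a vertex $v$ and no neighbor of $v$, then the stabilizer $K_v$ is open.
\end{Prop}
\begin{proof}
Put $|x|=d(v,xv)$ and $w(x)=[x,a]$. Since $a$ moves each vertex $u$ by the distance $2d(u,v)$, we have $|w(x)|=2|x|$. We write $w^{(m)}$ for the $m$th iterate of $w$, and note that $w^{(m)}(1)=1$.

Suppose that $K_v$ is not open, and fix a complete metric on $K$. We choose recursively $g_j\in K\setminus K_v$ and then $m_j$ with $2^{m_j}\ge4|g_j|$, and we put $F_j(x)=g_jw^{(m_j)}(x)$. Since $F_j(1)=g_j$, we can take $g_j$ so close to $1$ that
\[
F_n\circ\dots\circ F_j(1)\quad\text{and}\quad F_n\circ\dots\circ F_{j-1}(1)
\]
have distance less than $2^{-j}$ for all $n<j$. The limits $x_n=\lim_jF_n\circ\dots\circ F_j(1)$ then exist and satisfy $x_n=g_nw^{(m_n)}(x_{n+1})$. Therefore
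\[
|x_{n+1}|\le2^{-m_n}(|x_n|+|g_n|)\le(|x_n|+1)/4.
\]
So the integers $|x_n|$ are eventually $0$. But then $g_n\in K_v$ for large $n$, a contradiction.
\end{proof}

\begin{Cor}
Let $G$ be a closed group of automorphisms of a locally finite tree without leaves. Suppose that each vertex stabilizer $G_v$ is transitive on the neighbors of $v$. Then every abstract homomorphism with dense image from a Polish group to $G$ is continuous.
\end{Cor}
\begin{proof}
By Jordan's theorem, a transitive group on a finite set with at least two points contains an element without fixed points. So the elements of $G_v$ that fix no neighbor of $v$ form a nonempty open set. This set meets the image. By Proposition~\ref{TreeProp}, the preimage of each $G_v$ is open.
\end{proof}

\section{Comments}\label{OpenSection}

Three cases are not decided here.
\begin{enumerate}[\rm(1)]
\item We do not know whether every uniscalar, second countable, topologically simple, totally disconnected locally compact group is rigid. By Theorem~\ref{Criterion}, in a counterexample every diophantine set with nonempty interior would be dense.
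\item We do not know whether Theorem~C holds for all Polish domains.
\item We do not know whether Theorem~E holds for $k=\RR$. It fails for $k=\CC$.
\end{enumerate}

\end{document}
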